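\documentclass[11pt,letterpaper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{defn}[theorem]{Definition}
\theoremstyle{definition}
\newtheorem*{example}{Example}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\csw}{\mathbf{\bar{W}}}
\newcommand{\bv}{\bar{v}}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title{The Limits of Efficiency in Combinatorial Auctions with Budgets}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
When $n$ bidders have budgets, no truthful auction approximates the social
welfare better than the trivial factor $n$. Dobzinski and Paes Leme introduced
the \emph{liquid welfare} to get past this barrier, and asked whether truthful
mechanisms can approximate it well in combinatorial auctions.

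We show that for general valuations they cannot. No truthful-in-expectation
mechanism approximates the liquid welfare better than $(1-\epsilon)n$, even with
unlimited computation, identical public budgets and only
$m=O_\epsilon(n^3\log n)$ items. Handing everything to a random bidder is
therefore essentially optimal. For universally truthful mechanisms we also
determine the best ratio in terms of $m$. It is $m^{1/2-o(1)}$, and a
posted-price auction achieves $O(\sqrt m)$ with private budgets.

These bounds concern the liquid welfare of the realized allocation. If instead
each bidder's \emph{expected} value is capped by his budget, we give a
truthful-in-expectation $2$-approximation for arbitrary valuations and private
budgets.
\end{abstract}

\section{Introduction}

Large auctions, such as those for spectrum, have two features at once: the items
complement one another, and the bidders cannot always pay what the items are
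worth to them. The first feature alone creates no incentive problem. The VCG
mechanism is truthful and maximizes welfare for arbitrary valuations, so the
obstacles are computational.

Budgets break VCG, and they make the social welfare inapproximable within any
factor below the number of bidders $n$. Dobzinski and Paes Leme \cite{DPL}
therefore proposed the liquid welfare, $\sum_i\min\{v_i(X_i),B_i\}$, which counts
each bidder's value only up to his budget. They gave truthful $2$-approximations
for a divisible good with public budgets, and proved a lower bound of $4/3$.
Their objective has become the standard one for auctions with budgets. They left
open whether truthful mechanisms approximate it well in combinatorial auctions,
and whether unrestricted truthful mechanisms do better than computationally
efficient ones.

\subsection*{A VCG for Budgets?}

There was reason for optimism. In $0/1$ environments, VCG on the capped values
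maximizes the liquid welfare \cite{DPL}. In richer environments, mechanisms for
the social welfare have repeatedly been adapted to the liquid welfare with only a
constant loss \cite{FLP,KR}. One might expect that VCG can be adapted too.

Our main result is that it cannot, and that nothing can take its place. Once
valuations have complements, the factor $n$ that the liquid welfare was designed
to avoid comes back in full. The proof makes no assumption on running time,
communication, anonymity or the form of the mechanism. It allows randomization,
and all budgets are known and equal to $1$.

\subsection*{Agreeing on a Project}

Our hard instances simulate the choice of a public project. Each project is a way
of dividing the items, and two bidders can both be served only through the same
project. Some project is acceptable to everybody, so the optimum is $n$. We show
that a truthful mechanism serves about one bidder.

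For truthfulness in expectation, we give each project $c$ a copy for each bidder
who accepts it. The copy is far more valuable to that bidder and looks like $c$
to everyone else. Truthfulness lets us charge the service he gets through $c$ to
the service he gets through his own copy. Copies of different bidders exclude one
another, so the total charge is at most $1$. However, the copies need copies of
their own, and a mechanism can exploit the place where this process stops. The
main step is to let the process die out so that, for every bidder, the reports of
the others do not reveal where his own copies end.

For deterministic mechanisms we use a different argument, which needs fewer
projects. When the bidders rank the projects independently at random, a truthful
mechanism almost never serves even two of them together.

\subsection*{Related Work}

Lu and Xiao gave constant approximations to the liquid welfare with private
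budgets, for one divisible good \cite{LX15} and for several divisible goods in a
large market \cite{LX17}. The work closest to ours is that of Fotakis, Lotidis
and Podimata \cite{FLP}. They obtain a universally truthful $O(\log m)$
approximation for XOS bidders and note that their method also gives
$O(\sqrt{\log m})$. With known independent priors, Kroll and Reiffenh\"auser
\cite{KR} obtain constant ratios for subadditive bidders and for bounded
complementarities. For truthful mechanisms with unlimited computation, we know of
no earlier superconstant lower bound for the liquid welfare.

Impossibility results are known for neighboring questions. Truthfulness can be
incompatible with Pareto efficiency under budgets \cite{DLN}. Fadaei and Bichler
\cite{FB} prove a lower bound of $n$ for the revenue of deterministic auctions
with value-maximizing bidders. For the makespan, another objective that VCG does
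not optimize, the deterministic ratio is $n$ \cite{CKK}. Nisan \cite{Nisan}
showed that an $m^{1/2-\epsilon}$ approximation needs exponential communication,
regardless of incentives. We borrow from his proof the idea of encoding
alternatives as conflicting partitions of the items.

For random outcomes the literature has two conventions. The \emph{ex-post}
convention averages the liquid welfare of the realized allocation. It is the one
used for randomized truthful auctions in \cite{LX15,FLP}, and for equilibria in
\cite{AFGR}. The \emph{ex-ante} convention caps expected values, and is common in
work on the price of anarchy \cite{CV,KST}. We treat both.

\subsection*{Summary of Our Results}

Every truthful-in-expectation mechanism has ratio at least $(1-\epsilon)n$ with
$O_\epsilon(n^3\log n)$ items (Theorem \ref{thm:tie}). Every universally truthful
mechanism has ratio at least $n-1/n$ with $n^{2+o(1)}$ items (Theorem
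\ref{thm:universal}). The resulting bound of $m^{1/2-o(1)}$ is nearly matched by
an $O(\sqrt m)$ approximation that uses polynomial communication (Theorem
\ref{thm:upper}). So for universally truthful mechanisms and general valuations,
both questions of \cite{DPL} have negative answers: no good approximation exists,
and unlimited communication gains at most a factor $m^{o(1)}$. Under the ex-ante
convention, in contrast, a truthful-in-expectation $2$-approximation exists for
all valuations (Theorem \ref{thm:exante}).

We do not determine the exponent of $m$ for truthfulness in expectation. Our
bounds place it between $1/3$ and $1/2$. The hard instances use complements and
values far above the budgets, and they imply nothing for complement-free bidders.

\section{Preliminaries}

\subsection{Combinatorial auctions and truthfulness}

There are $n\ge2$ bidders and a set $M$ of $m$ indivisible items. Bidder $i$ has
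a monotone valuation $v_i:2^M\to\R_+$ with $v_i(\emptyset)=0$, and a budget
$B_i\in(0,\infty)$. If he receives $X_i$ and pays $\pi_i$, his utility is
$v_i(X_i)-\pi_i$ when $\pi_i\le B_i$, and $-\infty$ otherwise. A mechanism
outputs disjoint bundles, and charges each bidder an amount between zero and his
declared budget. Budgets are \emph{public} if the mechanism knows them, and
\emph{private} if they are reported along with the valuations.

A mechanism is \emph{truthful in expectation} if, whatever the others report, a
true report maximizes a bidder's expected utility. It is \emph{universally
truthful} if it is a distribution over deterministic truthful mechanisms. Our
lower bounds hold for public budgets and do not assume individual rationality.
Our upper bounds hold for private budgets.

\subsection{The liquid welfare}

Write $\bv_i(X)=\min\{v_i(X),B_i\}$. The liquid welfare of an allocation is
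$\csw=\sum_i\bv_i(X_i)$, and $\csw^*$ is its maximum. A mechanism is an
\emph{$\alpha$-approximation} if $\E[\csw]\ge\csw^*/\alpha$ on every instance.
Giving $M$ for free to a uniformly random bidder yields
$\frac1n\sum_i\bv_i(M)\ge\csw^*/n$, so the ratio $n$ is trivial to achieve. Lower
bounds survive the addition of worthless items and of bidders with zero
valuations.

\subsection{Auctions that simulate a public project}

\begin{defn}[Project System]
Let $C$ be a finite set of \emph{projects}. A project system consists of bundles
$S_i(c)\subseteq M$, for $i\in[n]$ and $c\in C$, such that for all $i\ne k$ we
have $S_i(c)\cap S_k(c')=\emptyset$ if and only if $c=c'$.
\end{defn}

Random partitions give a system with about $n^2\log|C|$ items \cite{Nisan}. For
fixed $n$ and $|C|\to\infty$, the theorem of Gargano, K\"orner and Vaccaro
\cite{GKV} on qualitatively independent partitions gives $O(n\log|C|)$ items. We
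need a similar saving when $\log|C|$ is as small as $n\log n$. Appendix
\ref{app} proves the following lemma.

\begin{lemma}\label{lem:system}
If $|C|\le2^D$, there is a project system with $m=O(nD+n^3)$ items, and one with
$m\le(nD+n^2)\cdot2^{O(\sqrt{\log n})}$ items.
\end{lemma}

Fix a project system and set all budgets to $1$. A \emph{type} is a function
$x_i:C\to\{0\}\cup[1,\infty)$, and it defines the valuation
\[
v_i(X)=\max\{x_i(c): S_i(c)\subseteq X\},\qquad\text{with }\max\emptyset=0.
\]
Bidder $i$ \emph{accepts} $c$ if $x_i(c)>0$. Run a truthful-in-expectation
mechanism on a profile $x$ of types. If $v_i(X_i)>0$, we say that $i$ is
\emph{served with} the project attaining this maximum, breaking ties by a fixed
order. Let $p_i(c;x)$ be the probability that he is served with $c$, and let
$\pi_i(x)$ be his expected payment. We write $p_i(x)$ for the vector of these
probabilities, and $p_i(F;x)$ for their sum over $F\subseteq C$. Both lower bounds
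use only the following facts.
\begin{enumerate}
\item The liquid welfare is the number of served bidders. If some project is
accepted by everybody, then $\csw^*=n$.
\item In every outcome, all served bidders are served with the same project.
\item For every profile $x$, bidder $i$ and type $x_i'$,
\begin{equation}\label{eq:ic}
x_i\cdot p_i(x)-\pi_i(x)\ \ge\ x_i\cdot p_i(x_i',x_{-i})-\pi_i(x_i',x_{-i}).
\end{equation}
\end{enumerate}
To see \eqref{eq:ic}, note that the left side is the utility from a true report.
A misreport that is served with $c$ receives a superset of $S_i(c)$, whose true
value is at least $x_i(c)$.

\section{A First Lower Bound: Truthfulness in Expectation}

In this section we show that the trivial mechanism is essentially optimal. We use
truthfulness only through the following form of Rochet's cycle monotonicity
\cite{Rochet}.

\begin{lemma}\label{lem:cycle}
If the random profiles $x$ and $(x_i',x_{-i})$ have the same finitely supported
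distribution, then $\E[(x_i'-x_i)\cdot p_i(x)]\le0$.
\end{lemma}

\begin{proof}
Let $U(x)=x_i\cdot p_i(x)-\pi_i(x)$. Inequality \eqref{eq:ic}, for true type
$x_i'$ and report $x_i$, gives
$U(x_i',x_{-i})\ge U(x)+(x_i'-x_i)\cdot p_i(x)$. The two values of $U$ have the
same expectation.
\end{proof}

We describe a project by its \emph{vector} $w\in\R_+^n$ of values. A multiset of
vectors becomes a profile once we \emph{name} them, that is, choose a bijection
with $C$.

\begin{example}
Take two bidders and the vectors $(1,1)$, $(H,1)$ and $(1,H)$, with $H>1$ and
random names. If bidder $1$ exchanges his values for the first two projects, the
distribution of the profile does not change. By Lemma \ref{lem:cycle} he is
served with $(H,1)$ at least as often as with $(1,1)$. Likewise, bidder $2$ is
served with $(1,H)$ at least as often as with $(1,1)$. Since $(H,1)$ and $(1,H)$
are never used together, $(1,1)$ contributes at most $1$ to the expected liquid
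welfare. However, the mechanism may still serve both bidders with $(H,1)$.
\end{example}

We will repeat the copying step, and gradually replace each project by projects
that fewer bidders accept. The replacement is hidden by the parity gadget of
visual secret sharing \cite{NS}.

\begin{defn}[Block]
Let $w\ne0$ be a vector and let $\beta\in\{0,1\}$. The block of $w$ with bit
$\beta$ consists of the vectors obtained from $w$ by zeroing a subset of
$\supp(w)$. The subset ranges over those of even size if $\beta=1$, and over
those of odd size if $\beta=0$.
\end{defn}

A block has $2^{|\supp(w)|-1}$ members, and it contains $w$ exactly when
$\beta=1$. Fix $i\in\supp(w)$. For each $Z\subseteq\supp(w)\setminus\{i\}$,
exactly one of $Z$ and $Z\cup\{i\}$ has the required parity. Call the
corresponding vector \emph{member $Z$} of the block. Its coordinates other than
$i$ do not depend on $\beta$. Whether its $i$-th coordinate is $w_i$ or $0$
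depends only on $|Z|$ and $\beta$.

Fix $\epsilon\in(0,\frac13)$ and put
\[
R=2+\lceil\epsilon^{-1}\ln(2^nn^2/\epsilon)\rceil,\qquad J=nR,\qquad
H=nJ/\epsilon.
\]

\begin{defn}[Layered Instance]
Layer $0$ is the single vector $(1,\dots,1)$. Layers $1,\dots,J$ are divided into
$n$ \emph{phases} of $R$ consecutive layers. Layer $t$, at position
$s\in\{1,\dots,R\}$ of its phase, is built as follows. All collections are
multisets.
\begin{itemize}
\item The \emph{parents} are the vectors of layer $t-1$ if $s=1$, and the
templates of layer $t-1$ if $s>1$.
\item For each parent $w$ and each $i\in\supp(w)$, layer $t$ has a
\emph{template}, called the \emph{$i$-child} of $w$. It is $w$ with its $i$-th
coordinate raised to $H^t$.
\item For each nonempty $T\subseteq[n]$, draw an independent bit $b_{t,T}$. It
equals $1$ with probability $(1-\epsilon)^{s-1}$ if $s<R$, and it is always $0$
if $s=R$.
\item Layer $t$ consists of one block for each template $w$, with bit
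$b_{t,\supp(w)}$.
\end{itemize}
The profile $x$ is obtained by naming the vectors of all layers with a uniformly
random bijection.
\end{defn}

Let $L_t\subseteq C$ be the projects of layer $t$. For $t\ge1$, let
$F_{i,t}=\{c\in L_t:x_i(c)=H^t\}$. Call the bits \emph{good} if they are all $0$
in every layer at position $R-1$.

\begin{lemma}\label{lem:layers}
The layered instance has the following properties.
\begin{enumerate}
\item[(i)] The templates, the sizes of the layers and the last layer of each
phase do not depend on the bits. Moreover, $\log|C|=O_\epsilon(n^2\log n)$.
\item[(ii)] $\csw^*=n$, and nobody accepts a project of $L_J$.
\item[(iii)] The sets $F_{i,t}$ are pairwise disjoint, and $x_i\le H^{t-1}$ on
$(L_0\cup\dots\cup L_t)\setminus F_{i,t}$.
\item[(iv)] The bits are good with probability at least $1-\epsilon/n$.
\end{enumerate}
\end{lemma}

\begin{proof}
The bits at position $R$ are constant and the size of a block does not depend on
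its bit, so the first claim of (i) follows by induction. A parent has at most $n$
children, and a block has at most $2^n$ members. Members of blocks become parents
only between phases. Hence $|C|\le(J+1)n^J2^{n^2}$, where $J=O_\epsilon(n^2)$.

Everybody accepts the project in layer $0$. A child has the support of its
parent, and a block with bit $0$ contains only vectors of smaller support. So the
largest support shrinks in each of the $n$ phases, which proves (ii). A template
of layer $t$ has one coordinate equal to $H^t$ and all others at most $H^{t-1}$,
which proves (iii). Finally, the bits fail to be good with probability at most
$n2^n(1-\epsilon)^{R-2}\le\epsilon/n$.
\end{proof}

The next lemma says that a bidder can promote almost a whole layer without
changing the distribution of the profile.

\begin{lemma}[Promotion]\label{lem:promotion}
Fix $i\in[n]$ and $t\in[J]$. There is a random type $x_i'$ such that:
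\begin{enumerate}
\item[(a)] $(x_i',x_{-i})$ has the same distribution as $x$;
\item[(b)] $x_i'=x_i$ on $L_{t+1}\cup\dots\cup L_J$;
\item[(c)] conditioned on any good bits and any naming, each $c\in L_{t-1}$ with
$x_i(c)>0$ has $x_i'(c)=H^t$ with probability at least $1-\epsilon$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $s$ be the position of $t$. We first define new bits $b'$. If $r>t$ or
$i\notin T$, put $b'_{r,T}=b_{r,T}$. For $T\ni i$, draw $b'_{r,T}$ afresh for all
$r<t$, and put
\[
b'_{t,T}=\begin{cases}
b_{t-1,T}\cdot\gamma_T&\text{if }1<s<R,\\
b_{t,T}&\text{if }s\in\{1,R\},
\end{cases}
\]
where the $\gamma_T$ are fresh independent bits of mean $1-\epsilon$. The new
bits are functions of disjoint sets of independent variables, and they have the
correct means. So $b'$ is distributed like $b$.

Build the layers from $b$ and from $b'$. The two constructions have the same
templates, so we can index their vectors by common \emph{slots}. Layer $0$ has
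one slot. A template $w$ with $i\notin\supp(w)$ has the same block in both
constructions, with one slot for each member. A template $w$ with $i\in\supp(w)$
has a slot $(w,Z)$ for each $Z\subseteq\supp(w)\setminus\{i\}$, which holds
member $Z$ of its block. The two vectors in a slot agree outside coordinate $i$.

Now pair some slots of layer $t-1$ with slots of layer $t$. Write $w^+$ for the
$i$-child of $w$.
\begin{itemize}
\item If $s=1$, layer $t-1$ is not random. Pair the slot of each of its vectors
$w$ having $w_i>0$ with the slot $(w^+,\emptyset)$.
\item If $s>1$, pair each slot $(w,Z)$ of layer $t-1$ having $i\in\supp(w)$ with
the slot $(w^+,Z)$.
\end{itemize}
The pairs are disjoint, and paired slots agree outside coordinate $i$. Let $x'$
be the profile built from $b'$, with the names used for $x$, except that paired
slots exchange their names. Then $x'_{-i}=x_{-i}$. Given $b$ and $b'$, the old
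naming is uniform, and hence so is the new one. This proves (a). Nothing changes
above layer $t$, which proves (b).

Let $c\in L_{t-1}$ have $x_i(c)>0$. If $s=1$, all bits of layer $t$ are $1$, so
the vector of $c$ in $x'$ is $w^+$ and $x_i'(c)=H^t$. If $s>1$, let $(w,Z)$ be
the slot of $c$ in $x$, and let $T=\supp(w)$. Member $Z$ keeps its $i$-th
coordinate under the bit $b_{t-1,T}$. Therefore $x_i'(c)=H^t$ whenever
$b'_{t,T}=b_{t-1,T}$. For $s<R$ this has conditional probability at least
$1-\epsilon$. For $s=R$ both bits are $0$, because $b$ is good. This proves (c).
\end{proof}

We can now prove the main theorem.

\begin{theorem}\label{thm:tie}
For every $\epsilon>0$ and $n\ge2$ there is $m=O_\epsilon(n^3\log n)$ such that no
truthful-in-expectation mechanism for $n$ bidders and $m$ items approximates the
liquid welfare by a factor better than $(1-\epsilon)n$. This holds with public
budgets all equal to $1$. For general $n$ and $m$, the ratio is
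$\Omega(\min\{n,(m/\log m)^{1/3}\})$.
\end{theorem}

\begin{proof}
By Lemmas \ref{lem:system} and \ref{lem:layers}(i), the layered instance can be
realized with $O_\epsilon(n^3\log n)$ items. Fix $i$ and $t$, take $x_i'$ from
Lemma \ref{lem:promotion}, and let $L'=\{c\in L_{t-1}:x_i'(c)=H^t\}$. By (b) and
Lemma \ref{lem:layers}(iii),
\[
(x_i'-x_i)\cdot p_i(x)\ \ge\ H^tp_i(L';x)-H^tp_i(F_{i,t};x)-H^{t-1}.
\]
Take expectations and apply Lemma \ref{lem:cycle}. A bidder is served only with
projects that he accepts, so (c) gives
\[
(1-\epsilon)\,\E\big[\one_{\rm good}\cdot p_i(L_{t-1};x)\big]
\ \le\ \E[p_i(L';x)]\ \le\ \E[p_i(F_{i,t};x)]+1/H.
\]
Sum over all $i\in[n]$ and $t\in[J]$. At most one project is used in any outcome,
and it belongs to at most one set $F_{i,t}$. So the right sides sum to at most
$1+nJ/H=1+\epsilon$. By Lemma \ref{lem:layers}(ii) and (iv), the left sides sum to
$(1-\epsilon)\E[\one_{\rm good}\cdot\csw]\ge(1-\epsilon)(\E[\csw]-\epsilon)$.
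Thus
\[
\E[\csw]\le\frac{1+2\epsilon}{1-\epsilon}\le\frac1{1-3\epsilon},
\]
while $\csw^*=n$ on every profile. Replacing $\epsilon$ by $\epsilon/3$ gives the
first claim. For the last claim, take $\epsilon=\frac12$ and use as many bidders
as the items allow.
\end{proof}

The payments cancel in Lemma \ref{lem:cycle}, so we never used the bounds on
them. The same lower bound therefore holds for maximizing the number of bidders
with positive value, when bidders are quasi-linear and transfers are
unrestricted.

\section{An $m^{1/2-o(1)}$ Lower Bound via Pairs of Bidders}

For universally truthful mechanisms we can reduce $\log|C|$ to $O(n\log n)$, and
we can take the bidders to be independent and identically distributed. Let
$K=|C|$ and $\theta\in(0,1)$.

\begin{defn}[Random Ranking]
A bidder draws independent uniform \emph{scores} $\xi(c)\in[0,1]$ for $c\in C$.
His type is $x(c)=2\,|\{d\in C:\xi(c)\le\xi(d)\le\theta\}|$.
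\end{defn}

He accepts the projects of score at most $\theta$, and he prefers lower scores.
We consider only score vectors with distinct entries. Values are even integers
and payments lie in $[0,1]$. For a deterministic mechanism, \eqref{eq:ic}
therefore implies the following.
\begin{quote}
$(*)$ If a bidder accepts $c$, and some report gets him served with $c$, then his
true report gets him served with a project whose score is at most that of $c$.
\end{quote}

Fix a deterministic truthful mechanism, two bidders (say $1$ and $2$), and the
types of all the others. Let $\xi$ and $\eta$ be the scores of bidders $1$ and
$2$. Let $A(\eta)$ be the set of projects $c$ such that, for some $\xi$, both
bidders are served with $c$ at $(\xi,\eta)$. Bidder $2$ accepts every project in
$A(\eta)$. For $c\in A(\eta)$, split the rest of $A(\eta)$ into
\[
P_c(\eta)=\{d\in A(\eta):\eta(d)<\eta(c)\},\qquad
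Q_c(\eta)=\{d\in A(\eta):\eta(d)>\eta(c)\}.
\]
Call $G\subseteq C\setminus\{c\}$ \emph{$c$-consistent} if, for every $\eta$ with
$c\in A(\eta)$,
\[
G\cap P_c(\eta)=\emptyset\quad\Longrightarrow\quad G\cap Q_c(\eta)=\emptyset.
\]

\begin{lemma}\label{lem:consistent}
Suppose that both bidders are served with $c$ at $(\xi,\eta_0)$, and let
$G=\{d:\xi(d)<\xi(c)\}$. Then $G\cap A(\eta_0)=\emptyset$, and $G$ is
$c$-consistent.
\end{lemma}

\begin{proof}
Bidder $1$ accepts all of $G$, so the first claim follows from $(*)$. Now take
any $\eta$ with $c\in A(\eta)$, and consider the profile $(\xi,\eta)$. By $(*)$,
bidder $1$ is served with a project $c'$ satisfying $\xi(c')\le\xi(d)$ for all
$d\in A(\eta)$. Bidder $2$ accepts $c$ and can obtain it by reporting $\eta_0$.
So he is served too, necessarily with $c'$, and $\eta(c')\le\eta(c)$. In
particular $c'\in A(\eta)$. If $c'\ne c$, then $c'\in G\cap P_c(\eta)$. If
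$c'=c$, then $G$ is disjoint from $A(\eta)$.
\end{proof}

Consistency constrains $G$ for all $\eta$ at once. We show by a second-moment
argument that a random set can rarely meet these constraints and also avoid
$P_c(\eta_0)$.

\begin{lemma}\label{lem:pair}
For independent random rankings, both bidders are served with probability at most
$5\delta$, where $\delta=(\theta(2+\ln K))^{1/9}$.
\end{lemma}

\begin{proof}
We may assume that $\delta<1$. Then $2\theta\le\delta$.

\medskip\noindent\emph{Step 1: removing atypical outcomes.}
Condition on $\eta$ with $a=|A(\eta)|\ge1$. By Lemma \ref{lem:consistent}, the
two bidders can be served together only with the project $c$ that minimizes $\xi$
on $A(\eta)$. Let $t=\xi(c)$ and $s=|Q_c(\eta)|$. Then $t$ is the minimum of $a$
independent uniform variables, and $s$ is uniform on $\{0,\dots,a-1\}$. Each of
the events
\[
ta>1/\delta,\qquad ta<\delta,\qquad 0<s<\delta a
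\]
has probability at most $\delta$, by Markov's inequality, a union bound and
counting, respectively. The event that $s=0$ and $t\le\theta$ requires bidder $1$
to accept one specific project, so it has probability at most $\theta$. If both
bidders are served and none of these four events occurs, then $t\le\theta$ and
$\eta$ belongs to
\[
Y_{c,t}=\{\eta:\ c\in A(\eta),\quad t|A(\eta)|\le1/\delta,\quad
t|Q_c(\eta)|\ge\delta^2\}.
\]

Now regard $c$ and $t$ as parameters, and let $\mu_{c,t}=\Pr[\eta\in Y_{c,t}]$.
Draw $\eta$ conditioned on $Y_{c,t}$. Independently, let $G$ contain each project
other than $c$ independently with probability $t$. This is the distribution of
$\{d:\xi(d)<\xi(c)\}$ given $\xi(c)=t$. Let $q_{c,t}$ be the probability that $G$
is $c$-consistent and disjoint from $P_c(\eta)$, with $q_{c,t}=0$ if
$\mu_{c,t}=0$. By Lemma \ref{lem:consistent},
\begin{equation}\label{eq:both}
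\Pr[\text{both are served}]\ \le\ 3\delta+\theta+
\sum_c\int_0^\theta\mu_{c,t}\,q_{c,t}\,dt.
\end{equation}
The pairs $(c,t)$ with $\mu_{c,t}<1/K$ contribute at most $\theta$ to the last
term. A given $\eta$ lies in $Y_{c,t}$ only for $c\in A(\eta)$ and
$t\le1/(\delta|A(\eta)|)$, so $\sum_c\int_0^\theta\mu_{c,t}\,dt\le1/\delta$. It
suffices to prove that $q_{c,t}\le\delta^2$ whenever $\mu_{c,t}\ge1/K$. Then
\eqref{eq:both} is at most $4\delta+2\theta\le5\delta$.

\medskip\noindent\emph{Step 2: the second moment.}
Fix such $c$ and $t\le\theta$. From now on, $\eta$ and $\eta'$ are independent
samples conditioned on $Y_{c,t}$, with associated sets $A,P,Q$ and $A',P',Q'$.
The variables $\chi_d=1-\one[d\in G]/t$, for $d\neq c$, are independent, with mean
zero and second moment at most $1/t$. Define
\[
g_\eta(G)=\one[G\cap P=\emptyset]\cdot\frac1{|Q|}\sum_{d\in Q}\chi_d,
\qquad g(G)=\E_\eta[g_\eta(G)].
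\]
If $G$ is $c$-consistent, then $g_\eta(G)=\one[G\cap P=\emptyset]$ for every
$\eta\in Y_{c,t}$. Therefore $q_{c,t}\le\E_G|g|\le(\E_G[g^2])^{1/2}$.

The quantity $\E_G[g_\eta g_{\eta'}]$ is the average, over $d\in Q$ and
$d'\in Q'$, of
\[
\E_G\big[\one[G\cap(P\cup P')=\emptyset]\,\chi_d\,\chi_{d'}\big].
\]
Fix $d\in Q$, and note that $d\notin P$ and $d\ne c$. There are three cases.
\begin{itemize}
\item If $d\notin A'$, then $\chi_d$ is independent of the other factors, and
every term vanishes.
\item If $d\in Q'$, the same holds except when $d'=d$. The average over $d'$ is
at most $1/(t|Q'|)\le\delta^{-2}$.
\item If $d\in P'$, then $\chi_d=1$ whenever the indicator is nonzero. Since
$\chi_{d'}\le1$, every term is at most $1\le\delta^{-2}$.
\end{itemize}
It follows that
\begin{equation}\label{eq:overlap}
\E_G[g_\eta g_{\eta'}]\le\frac{|Q\cap A'|}{\delta^2|Q|}
\le\frac{t\,|Q\cap A'|}{\delta^4}.
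\end{equation}

\medskip\noindent\emph{Step 3: overlaps are small.}
Fix $\eta'$. Let $N$ be the number of $d\in A'$ with $\eta(d)\le\theta$, so that
$|Q\cap A'|\le N$. Without the conditioning on $Y_{c,t}$, the variable $N$ is
binomial and $\E[\exp N]\le\exp(2\theta|A'|)$. Conditioning multiplies this
expectation by at most $K$. Jensen's inequality then gives
$\E[N\mid Y_{c,t}]\le2\theta|A'|+\ln K$. Substituting in \eqref{eq:overlap}, and
using $t|A'|\le1/\delta$ and $t\le\theta$, we get
\[
\E_G[g^2]\le\frac{2\theta/\delta+\theta\ln K}{\delta^4}
\le\frac{\theta(2+\ln K)}{\delta^5}=\delta^4.
\]
Hence $q_{c,t}\le\delta^2$.
\end{proof}

\begin{theorem}\label{thm:universal}
For every $n\ge2$ there is $m\le n^2\cdot2^{O(\sqrt{\log n})}$ such that no
universally truthful mechanism for $n$ bidders and $m$ items approximates the
liquid welfare by a factor better than $n-1/n$. This holds with public budgets all
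equal to $1$. For general $n$ and $m$, the ratio is at least
$\min\{n-1/n,\ \sqrt m\cdot2^{-O(\sqrt{\log m})}\}$.
\end{theorem}

\begin{proof}
Take $\theta=(10n)^{-40}$ and $K=(10n)^{41n}$, and give the bidders independent
random rankings. Since $\log K=O(n\log n)$, Lemma \ref{lem:system} gives the
bound on $m$. The probability that no project is accepted by everybody is at most
$\exp(-K\theta^n)\le\frac1{2n^2}$. So $\E[\csw^*]\ge n(1-\frac1{2n^2})$.

We have $2+\ln K\le(10n)^4$, and hence $\delta\le(10n)^{-4}$. The number of served
bidders is at most $1$ plus the number of served pairs. By Lemma \ref{lem:pair},
every deterministic truthful mechanism satisfies
\[
\E[\csw]\le1+\binom n2\cdot5\delta\le1+\frac1{2n^2}.
\]
The same bound holds for a distribution over such mechanisms, so the ratio is at
least $n(1-1/n^2)$. The last claim follows by using as many bidders as the items
allow.
\end{proof}

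\section{A Nearly Matching Upper Bound with Private Budgets}

We now show that the exponent in Theorem \ref{thm:universal} is optimal. The
auction adapts the random sampling mechanism of Dobzinski, Nisan and Schapira
\cite{DNS}, using the budget-constrained demand of \cite{FLP}.

For a set $I$ of bidders, let $\Lambda(I)$ be the value of the configuration LP
for the capped valuations. This LP maximizes
$\sum_{i\in I}\sum_X y_{i,X}\bv_i(X)$ over $y\ge0$, subject to
$\sum_Xy_{i,X}\le1$ for each bidder $i$ and
$\sum_i\sum_{X\ni j}y_{i,X}\le1$ for each item $j$. It can be solved with
polynomially many demand queries to the functions $\bv_i$ \cite{BN}.

\begin{defn}[Sample-and-Post]
Place each bidder independently in a sample $I$ with probability $\frac12$.
Sampled bidders receive and pay nothing. Let $h_I=\max_{i\in I}\bv_i(M)$, or $0$
if $I$ is empty. Choose one of three offers uniformly at random:
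\begin{itemize}
\item the bundle $M$ at price $2h_I$;
\item the bundle $M$ at price $h_I/2$;
\item each item separately at price $p=\Lambda(I)/(8m)$.
\end{itemize}
Visit the other bidders in a fixed order. Each takes a utility-maximizing option
among those that are still available and that he can afford. He takes nothing
unless his utility would be positive.
\end{defn}

\begin{theorem}\label{thm:upper}
Sample-and-Post is universally truthful and individually rational with private
budgets. It is a $384\sqrt m$-approximation to the liquid welfare for all monotone
valuations.
\end{theorem}

The analysis follows the standard pattern and appears in Appendix \ref{app}.

\section{A $2$-Approximation for the Ex-Ante Liquid Welfare}

For a lottery $y$ over allocations, let $v_i(y)$ be the expected value of bidder
$i$. The \emph{ex-ante liquid welfare} of $y$ is $\sum_i\min\{v_i(y),B_i\}$. For
deterministic mechanisms it coincides with $\csw$, so our lower bounds apply to
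them unchanged. With randomization the picture is very different.

The auction below is a variant of the partial allocation mechanism of Cole,
Gkatzelis and Goel \cite{CGG}, in which a bidder pays for his externality by
giving up part of his allocation. We shift their logarithmic objective and add
money. Deterring inflated budget reports by sometimes charging the whole budget
is an idea of Bhattacharya, Conitzer, Munagala and Xia \cite{BCMX}.

\begin{defn}[Logarithmic Auction]
Let $\phi_i(u)=B_i\ln(1+u/B_i)$, and let the lottery $y^*$ maximize
$\sum_i\phi_i(v_i(y))$. Put
\[
\Delta_i(y)=\max_{y'}\sum_{k\ne i}\phi_k(v_k(y'))-\sum_{k\ne i}\phi_k(v_k(y)),
\qquad f_i=\exp(-\Delta_i(y^*)/B_i).
\]
Draw an allocation from $y^*$. Independently, bidder $i$ keeps his bundle with
probability $f_i$, and otherwise receives nothing. He is charged $B_i$ with
probability $1-f_i$, and otherwise pays nothing.
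\end{defn}

\begin{theorem}\label{thm:exante}
For arbitrary valuations and private budgets, the Logarithmic Auction is truthful
in expectation and individually rational in expectation. Its ex-ante liquid
welfare is at least half that of any lottery.
\end{theorem}

\begin{proof}
Fix the reports of the others. This fixes the function $\Delta_i\ge0$. For the
true valuation $v_i$, define
\[
\Psi(y,b)=(b+v_i(y))\exp(-\Delta_i(y)/b)-b.
\]
A report with budget $b\le B_i$ that leads to the lottery $y$ has expected utility
$\Psi(y,b)$. At the true budget,
\[
\Psi(y,B_i)=B_i\exp\Big(\frac{\phi_i(v_i(y))-\Delta_i(y)}{B_i}\Big)-B_i.
\]
The lottery $y^*$ chosen under a true report maximizes this expression. Comparing
with a lottery that has $\Delta_i=0$ shows that $\Psi(y^*,B_i)\ge0$. This is
individual rationality, and it says that $\Delta_i(y^*)\le\phi_i(v_i(y^*))$.

Consider a report with budget $b\ne B_i$ that leads to $y$. If $b>B_i$, the
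utility is $-\infty$ unless $\Delta_i(y)=0$, in which case it equals
$v_i(y)=\Psi(y,B_i)$. If $b<B_i$, the report can be profitable only when
$\Psi(y,b)\ge0$, that is, when $b\ln(1+v_i(y)/b)\ge\Delta_i(y)$. The left side is
nondecreasing in $b$, so this inequality persists as $b$ grows. Wherever it holds,
setting $z=\Delta_i(y)/b$ gives
\[
\partial_b\Psi(y,b)=e^{-z}\big(1+(1+v_i(y)/b)z\big)-1\ \ge\ e^{-z}+z-1\ \ge\ 0.
\]
Hence $\Psi(y,b)\le\Psi(y,B_i)\le\Psi(y^*,B_i)$, which proves truthfulness.

For the approximation, let $u_i=v_i(y^*)$ and
$\lambda_i=\phi_i'(u_i)=B_i/(B_i+u_i)$. Note that
$\lambda_iu_i=(1-\lambda_i)B_i\le B_i$. The bound $\Delta_i(y^*)\le\phi_i(u_i)$
gives $f_i\ge\lambda_i$. So the auction has ex-ante liquid welfare
$\sum_i\min\{f_iu_i,B_i\}\ge\sum_i\lambda_iu_i$. For any lottery $y$, the
first-order condition at $y^*$ gives
$\sum_i\lambda_iv_i(y)\le\sum_i\lambda_iu_i$. Therefore
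\[
\sum_i\min\{v_i(y),B_i\}\le\sum_i\big(\lambda_iv_i(y)+(1-\lambda_i)B_i\big)
\le2\sum_i\lambda_iu_i.\qedhere
\]
\end{proof}

\begin{thebibliography}{99}\small

\bibitem{AFGR} Y. Azar, M. Feldman, N. Gravin and A. Roytman. Liquid price of
anarchy. In \emph{SAGT}, 2017.

\bibitem{Behrend} F. A. Behrend. On sets of integers which contain no three terms
in arithmetical progression. \emph{Proc. Natl. Acad. Sci. USA} 32, 1946.

\bibitem{BCMX} S. Bhattacharya, V. Conitzer, K. Munagala and L. Xia. Incentive
compatible budget elicitation in multi-unit auctions. In \emph{SODA}, 2010.

\bibitem{BN} L. Blumrosen and N. Nisan. On the computational power of demand
queries. \emph{SIAM J. Comput.} 39, 2009.

\bibitem{CV} I. Caragiannis and A. A. Voudouris. Welfare guarantees for
proportional allocations. \emph{Theory Comput. Syst.} 59, 2016.

\bibitem{CKK} G. Christodoulou, E. Koutsoupias and A. Kov\'acs. A proof of the
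Nisan--Ronen conjecture. In \emph{STOC}, 2023.

\bibitem{CGG} R. Cole, V. Gkatzelis and G. Goel. Mechanism design for fair
division. In \emph{EC}, 2013.

\bibitem{DLN} S. Dobzinski, R. Lavi and N. Nisan. Multi-unit auctions with budget
limits. \emph{Games Econ. Behav.} 74, 2012.

\bibitem{DNS} S. Dobzinski, N. Nisan and M. Schapira. Truthful randomized
mechanisms for combinatorial auctions. In \emph{STOC}, 2006.

\bibitem{DPL} S. Dobzinski and R. Paes Leme. Efficiency guarantees in auctions
with budgets. In \emph{ICALP}, 2014. arXiv:1304.7048.

\bibitem{FB} S. Fadaei and M. Bichler. Truthfulness with value-maximizing
bidders. arXiv:1607.03821, 2016.

\bibitem{FLP} D. Fotakis, K. Lotidis and C. Podimata. A bridge between liquid and
social welfare in combinatorial auctions with submodular bidders. In \emph{AAAI},
2019. arXiv:1809.01803.

\bibitem{GKV} L. Gargano, J. K\"orner and U. Vaccaro. Sperner capacities.
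\emph{Graphs Combin.} 9, 1993.

\bibitem{KR} T. Kroll and R. Reiffenh\"auser. Generalized prophet inequalities
for online auctions. arXiv:2609.39887, 2026.

\bibitem{KST} T. Kroll, G. Sch\"afer and A. Tsikiridis. Tight liquid welfare
guarantees for auctions with budgets. arXiv:2609.39532, 2026.

\bibitem{LX15} P. Lu and T. Xiao. Improved efficiency guarantees in auctions with
budgets. In \emph{EC}, 2015.

\bibitem{LX17} P. Lu and T. Xiao. Liquid welfare maximization in auctions with
multiple items. In \emph{SAGT}, 2017.

\bibitem{NS} M. Naor and A. Shamir. Visual cryptography. In \emph{EUROCRYPT},
1994.

\bibitem{Nisan} N. Nisan. The communication complexity of approximate set packing
and covering. In \emph{ICALP}, 2002.

\bibitem{Rochet} J.-C. Rochet. A necessary and sufficient condition for
rationalizability in a quasi-linear context. \emph{J. Math. Econ.} 16, 1987.

\end{thebibliography}

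\appendix
\section{Missing Proofs}\label{app}

\begin{proof}[Proof of Lemma \ref{lem:system}]
As in Behrend's construction \cite{Behrend}, we use many lattice points in convex
position inside a small box. Fix an integer $\kappa\ge1$. Let $\ell$ be the least
power of two with $q=\ell^\kappa\ge n$, so that $\ell<2n^{1/\kappa}$ and
$q<2^\kappa n$. Let $\Gamma$ be the vector space over $\mathbb F_2$ with $q$
elements, and give the bidders distinct labels $g_1,\dots,g_n\in\Gamma$. Let
$V=\{0,\dots,\ell-1\}^\kappa$ and fix a bijection $\lambda:V\to\Gamma$. For
$a\in V$, put $z(a)=(a,\|a\|^2)\in\mathbb Z^{\kappa+1}$.

Let $L=\kappa\ell^2+\lceil D/q\rceil$ and $\Omega=V\times\{0,\dots,L-1\}$. Since
$|\Omega|\ge D$, we may identify the projects with distinct subsets of $\Omega$.
The set of \emph{sites} $\Omega+z(V)$ has at most $2^{\kappa+1}qL$ points. For
$c\subseteq\Omega$ and a site $s$, define
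\[
f_c(s)=\sum_{a\in V:\ s-z(a)\in c}\lambda(a)\ \in\Gamma.
\]
The items are the pairs $(s,g)$ of a site and an element of $\Gamma$. The bundles
are
\[
S_i(c)=\{(s,f_c(s)+g_i): s\text{ is a site}\}.
\]
For a fixed project, the bundles of different bidders are disjoint.

Now let $c\ne c'$ and $i\ne k$. The symmetric difference $d$ of $c$ and $c'$ is
nonempty, and $f_c+f_{c'}=f_d$. Choose $a\in V$ with $\lambda(a)=g_i+g_k$, and
consider the linear function $\psi(y,h)=h-2\langle a,y\rangle$ on
$\R^\kappa\times\R$. We have $\psi(z(a'))-\psi(z(a))=\|a'-a\|^2$. Let $w$
minimize $\psi$ on $d$, and let $s=w+z(a)$. For $a'\ne a$ we get
$\psi(s-z(a'))<\psi(w)$, so $s-z(a')\notin d$. Hence $f_d(s)=\lambda(a)$, which
means that $f_c(s)+g_i=f_{c'}(s)+g_k$. So $S_i(c)$ and $S_k(c')$ intersect.

Since $L\le2\kappa\ell^2+D/q$, the number of items is at most
\[
2^{\kappa+1}q^2L\ \le\ 2^{2\kappa+1}nD+\kappa\,2^{3\kappa+4}\,n^{2+2/\kappa}.
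\]
The choices $\kappa=2$ and $\kappa=\lceil\sqrt{\log_2n}\rceil$ give the two
bounds.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:upper}]
Fix the random choices. The options offered to a bidder do not depend on his
report, and he receives the best one that he can afford. This gives truthfulness
and individual rationality. It also shows that $\bv_i(X_i)$ is at least the
payment of bidder $i$.

Let $\Lambda=\Lambda([n])\ge\csw^*$, and assume that $\Lambda>0$. Let $h\ge h'$ be
the two largest values of $\bv_i(M)$, and note that $h>0$.

\medskip\noindent\emph{Case I: $h>\Lambda/(8\sqrt m)$.}
With probability $\frac14$, the top bidder is outside the sample and the second is
inside, so that $h_I=h'$. Suppose that $h>2h'$. At price $2h'$ only the top bidder
buys, and the liquid welfare is $h$. (If $h'=0$, the others value $M$ at zero,
since budgets are positive.) Suppose instead that $h\le2h'$. The top bidder would
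buy at price $h'/2$, so somebody does, and the liquid welfare is at least
$h'/2\ge h/4$. In both cases
$\E[\csw]\ge\frac14\cdot\frac13\cdot\frac h4\ge\Lambda/(384\sqrt m)$.

\medskip\noindent\emph{Case II: $h\le\Lambda/(8\sqrt m)$.}
Let $y$ be an optimal LP solution, and let $w_i=\sum_Xy_{i,X}\bv_i(X)\le h$. The
sum $\sum_{i\in I}w_i$ has mean $\Lambda/2$ and variance at most $h\Lambda/4$. By
Chebyshev's inequality it lies in $[\Lambda/4,3\Lambda/4]$ with probability at
least $1-4h/\Lambda\ge\frac12$. Suppose that this happens and that item prices are
chosen. Then $\Lambda/(32m)\le p\le\Lambda/(8m)$.

Let $Z$ be the set of sold items. For $i\notin I$ and any bundle $X$ disjoint from
$Z$, we have $\bv_i(X_i)\ge\bv_i(X)-p|X|$. Indeed, if $p|X|>B_i$ the right side is
negative. Otherwise $i$ could have bought $X$, so $v_i(X_i)\ge v_i(X)-p|X|$, and
capping both values at $B_i$ preserves this inequality. Multiply by $y_{i,X}$ and
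sum. The bundles that meet $Z$ have total weight at most $|Z|$, and each has
capped value at most $h$. Therefore
\[
\csw\ \ge\ \sum_{i\notin I}w_i-h|Z|-pm\ \ge\ \Lambda/8-h|Z|.
\]
If $|Z|\le\sqrt m/2$, this is at least $\Lambda/16$. Otherwise
$\csw\ge p|Z|\ge\Lambda/(64\sqrt m)$. The event we assumed has probability at
least $\frac16$, so again $\E[\csw]\ge\Lambda/(384\sqrt m)$.
\end{proof}

\end{document}
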